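\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\def\cbar{\widehat{\mathbb C}}
\def\al{\alpha}\def\be{\beta}\def\g{\gamma}\def\G{\Gamma}
\def\la{\lambda}\def\La{\Lambda}\def\de{\delta}
\def\wt{\widetilde}\def\sm{\setminus}
\def\cdim{\operatorname{confdim}}\def\Mod{\operatorname{Mod}}
\def\diam{\operatorname{diam}}\def\dist{\operatorname{dist}}

\begin{document}
\title{Cantor multicurves and the Loewner property\\ of Julia sets
\footnote{2020 Mathematics Subject Classification: 37F10, 37F20, 30L10}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a hyperbolic post-critically finite rational map whose Julia set has Ahlfors regular conformal dimension $Q>1$. We prove that the Julia set has the combinatorial Loewner property, unless an invariant multicurve already accounts for the dimension $Q$, either by a Cantor set of Jordan curves or by a small rational map. The conformal dimension is therefore always carried by one of two models, a Cantor multicurve or a combinatorially Loewner carpet. In particular, if $f$ has no invariant multicurve and its Julia set is a carpet, then this carpet is combinatorially Loewner. No symmetry is assumed.
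\end{abstract}

\section{Introduction}

A post-critically finite rational map can often be cut into simpler maps along an invariant system of curves. Pilgrim \cite{Pi} developed this operation at the level of homotopy. Cui, Peng and Tan \cite{CPT} found a class of curve systems, the {\it Cantor multicurves}, for which the cut can be made inside the Julia set. Such a multicurve produces uncountably many disjoint Jordan curves, nearly all of them wandering, and it splits off finitely many renormalizations. Further decompositions were obtained in \cite{DHS, CGZ, CYY}. These results stop at the maps which cannot be cut any more, and they leave open what the geometry of those maps is. For three-manifolds the corresponding question is answered by geometrization. Our aim is a theorem of this kind for hyperbolic Julia sets.

The geometry in question is the quasisymmetric one, which is constant on a hyperbolic component. Its basic invariant is the Ahlfors regular conformal dimension $Q$. This is the exponent above which discrete moduli of curve families decay \cite{Ca}, and it can be estimated by energies of graph maps \cite{PT}. Park \cite{Pa} determined when $Q=1$. Ha\"{\i}ssinsky and Pilgrim \cite{HP2, HP3} showed that invariant multicurves give lower bounds for $Q$.

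In a Cantor set of circles all the modulus runs in one direction. The opposite behavior is the {\it combinatorial Loewner property} of Kleiner and Bourdon-Kleiner \cite{Kl, BK}: at the exponent $Q$ there is modulus in every direction and at every scale, and never too much. It is the quasisymmetrically invariant counterpart of the Loewner property of the round sphere. It is known for the square carpet and the Menger sponge, for boundaries of some Coxeter groups and buildings \cite{BK, Cl}, and for some spaces built by edge replacement \cite{AE}. The proofs use reflections or other explicit symmetries to turn a curve in a new direction. A rational map usually has no symmetry. The property is discussed for expanding dynamical systems in \cite[Appendix A]{HP4}, but we know of no earlier proof of it for a Julia set other than the sphere.

We will show that these two behaviors are the only ones, with planarity taking the place of symmetry. Call a closed curve {\it thick} if its homotopy class carries a definite part of the total modulus. Families of curves which cross can be spliced, so the thick curves fill an invariant subsurface. If this subsurface is everything we obtain the Loewner property. If it is not, its boundary is an invariant multicurve. The main difficulty is that there may be no useful thick curve at all, because the extremal curves may be long and nearly disjoint and converge to an irrational lamination. We exclude this with the Teichm\"uller flow. A second difficulty is that all these arguments take place up to homotopy. The actual size of the curves is recovered by a bootstrap.

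Several ideas are borrowed. Looking for the curves which carry a definite part of the modulus is the strategy of \cite{BK}. The energies of \S2 and their submultiplicativity are those of D.~Thurston and Pilgrim \cite{Th, PT}. The last step in \S4 is Masur's argument for unique ergodicity \cite{Ma}, and the chain of scales in \S6.2 follows Bonk and Kleiner \cite{BoK}. The effect of forgetting punctures on a measured foliation, which is the subject of \S4, is also studied by Kahn and Park \cite{KP}.

\vskip 0.24cm
{\bf Statements}. A {\bf marked map} $(f,P)$ is a hyperbolic post-critically finite rational map $f$, together with a finite subset $P$ of its Fatou set which contains the critical values and satisfies $f(P)\subset P$ and $\#P\ge3$. The main case is the post-critical set $P=P_f$. Every cycle in $P$ contains a critical point. We write $J_f$ for the Julia set and put $S=\cbar\sm P$.

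A Jordan curve in $S$ is {\bf trivial}, {\bf peripheral} or {\bf essential} according as its poorer side contains no point, one point, or at least two points of $P$. A {\bf multicurve} $\G$ is a non-empty family of disjoint, pairwise non-homotopic essential curves. It is {\bf stable} if each essential component of $f^{-1}(\G)$ is homotopic to a curve of $\G$. It is {\bf completely stable} if in addition every curve of $\G$ arises in this way. For $p\ge1$ define a matrix $A_p(\G)=(a_{\g\be})$ by
$$
a_{\g\be}=\sum_{\al}\deg(f:\al\to\be)^{1-p},
$$
where $\al$ runs over the components of $f^{-1}(\be)$ homotopic to $\g$. Let $\la_p(\G)$ be its leading eigenvalue. Following \cite{CPT}, $\G$ is a {\bf Cantor multicurve} if every row sum of $A_1(\G)^n$ tends to infinity with $n$.

A completely stable multicurve cuts $S$ into pieces on which $f$ acts up to homotopy. The return map to a periodic piece, with its boundary curves collapsed to marked points, is equivalent to a marked map (see \S3.2). We call it a {\bf small map} of $f$.

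Let $X$ be a compact metric space. Its {\bf conformal dimension} $\cdim X$ is the infimum of the Hausdorff dimensions of the Ahlfors regular spaces quasisymmetric to $X$. Cover $X$ by the balls of radius $\epsilon$ centered on a maximal $\epsilon$-separated set. For a curve family $\mathcal F$, let $\Mod_p(\mathcal F,\epsilon)$ be the infimum of $\sum\rho(B)^p$ over the non-negative functions $\rho$ on these balls such that the balls meeting any given curve of $\mathcal F$ have total weight at least $1$. For disjoint non-degenerate continua $A,A'$, let $\mathcal F(A,A')$ be the family of curves joining them, and put
$$
\Delta(A,A')=\dist(A,A')/\min(\diam A,\diam A').
$$

\begin{definition}[\cite{BK}]
An arcwise connected, doubling, compact space has the {\bf combinatorial $p$-Loewner property} if there are positive increasing functions $\Phi,\Psi$ on $(0,\infty)$, with $\Psi(t)\to0$ as $t\to0$, such that
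$$
\Phi\big(\Delta(A,A')^{-1}\big)\le\Mod_p\big(\mathcal F(A,A'),\epsilon\big)\le\Psi\big(\Delta(A,A')^{-1}\big)
$$
for all such $A,A'$ and all $\epsilon\le\min(\diam A,\diam A')$.
\end{definition}

This property is a quasisymmetric invariant, and for $p>1$ it excludes local cut points \cite[\S2]{BK}.

\begin{theorem}\label{main}{\bf (trichotomy)}
Let $(f,P)$ be a marked map with $Q=\cdim J_f>1$. Then at least one of the following holds. \\
\indent (a) There is a Cantor multicurve $\G$ with $\la_Q(\G)=1$. \\
\indent (b) There is a small map $g$ with $\cdim J_g=Q$. \\
\indent (c) $J_f$ has the combinatorial $Q$-Loewner property.
\end{theorem}

One always has $\la_Q(\G)\le1$ and $\cdim J_g\le Q$ (see \S3). So (a) and (b) say that one of the lower bounds coming from a decomposition is sharp. In case (a) the dimension is explicit, and by \cite[Theorem 1.1]{CPT} the multicurve is realized by uncountably many Jordan curves in $J_f$. Case (b) can be iterated. Call a map obtained from $f$ by passing to a small map finitely many times, possibly zero, a {\bf factor} of $f$.

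\begin{theorem}\label{models}{\bf (the two models)}
Let $(f,P)$ be a marked map with $Q=\cdim J_f>1$. Then an iterate of $f$ has a Cantor multicurve $\G$ with $\la_Q(\G)=1$, or a factor of $f$ has as its Julia set a Sierpi\'nski carpet of conformal dimension $Q$ with the combinatorial $Q$-Loewner property.
\end{theorem}

\begin{corollary}\label{indec}{\bf (indecomposable maps)}
Let $(f,P)$ be a marked map with no completely stable multicurve. Then $J_f$ is a Sierpi\'nski carpet if and only if it has the combinatorial $p$-Loewner property for some $p>1$.
\end{corollary}

The hypothesis of the corollary is automatic when $\#P=3$. An example is the barycentric subdivision map $\frac4{27}(z^2-z+1)^3/(z^2-z)^2$, whose Julia set is a carpet (see \cite{PT}). A hyperbolic rational map with connected Julia set is quasiconformally conjugate, near that set, to a post-critically finite one \cite{Mc}. So the results apply to all connected hyperbolic Julia sets. We do not claim that the three cases of Theorem \ref{main} exclude one another; see \S6.4.

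\vskip 0.24cm
{\bf Outline of the paper}. In \S2 we express moduli by weights on graphs. In \S3 we estimate the part of the modulus which does not cross a multicurve. Irrational laminations are treated in \S4. In \S5 we prove that all closed curves are thick when (a) and (b) fail. The theorems are deduced in \S6.

\section{Weights on graphs}

Fix a marked map $(f,P)$. Put $J=J_f$ and $Q=\cdim J$. Let $p>1$ and $1/p+1/q=1$. The constants $C,c>0$ may change from line to line. They do not depend on the levels $n,m,j$ unless this is indicated.

\subsection{Expansion}

Put $S_n=f^{-n}(S)$. Surround the points of $P$ by small disjoint discs in the Fatou set, each mapped by $f$ into one of them. Let $V$ be the complement of these discs and $V_n=f^{-n}(V)$. The sets $V_n$ decrease to $J$. Let $d_0$ be the path metric on $V$ given by the hyperbolic metric of $S$, and let $d_n$ be the path metric on $V_n$ pulled back from it by $f^n$. By the Schwarz lemma there is $\La>1$ such that the $d_{n+1}$-length of a path is at least $\La$ times its $d_n$-length. For a path $\al$ in $V$, let $|\al|$ be the infimum of the $d_0$-lengths in its homotopy class with fixed ends. Then
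\begin{equation}\label{exp}
|\al|\le\La^{-1}|f\al|\qquad\text{for }\al\subset V_1.
\end{equation}
The same holds for free homotopy classes of loops. In particular there is no Levy cycle: an essential curve is never homotopic to an iterated preimage which maps onto it with degree one.

Fix a rose $G\subset V$, with vertex $o$, which is a deformation retract of $V$. Then $G_n=f^{-n}(G)$ is a deformation retract of $V_n$ and of $S_n$. A {\bf class} is a free homotopy class of loops in $S$. Its length $\ell(\g)$ is the number of edges of its reduced representative in $G$. The universal cover of $V$ is quasi-isometric to the tree $\wt G$, so $\ell(\g)$ is comparable to the least $d_0$-length in $\g$. For a loop $\al$ in $S_j$, let $[\al]_j$ be the reduced loop in $G_j$ homotopic to it in $S_j$.

We write $i$ for the geometric intersection number in $S$. Two classes {\bf cross} if it is positive. By lifting geodesic representatives,
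\begin{equation}\label{int}
i(\al,\be)\le i(f^k\al,f^k\be)\qquad\text{for loops }\al,\be\subset S_k.
\end{equation}

Suppose that a map $\chi$ from a graph $H\subset S$ to $S$ is homotopic to the inclusion. Lifting the homotopy by $f^j$ gives a map $\chi^j:f^{-j}(H)\to S_j$, homotopic in $S_j$ to the inclusion, with $f^j\chi^j=\chi f^j$. It sends each fiber of $f^j$ bijectively to a fiber. The same applies to a graph $H$ which is only mapped to $S$, if $f^{-j}(H)$ is read as the pulled back covering.

\subsection{Energy and nets}

A {\bf weight} $\rho$ on a finite graph is a non-negative function on its edges. It gives each path a length $\ell_\rho(\al)$, counted with multiplicity. If the graph is mapped to $S$, let $\ell_\rho[\g]$ be the infimum of the lengths of its loops in the class $\g$. The weight is {\bf admissible} if $\ell_\rho[\g]\ge\ell(\g)$ for all $\g$. The {\bf energy} at level $n$ is
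$$
E_n=\inf\{\|\rho\|_p:\ \rho\text{ is an admissible weight on }G_n\}.
$$
Admissible weights will be taken positive, which does not change the infimum. We use a theorem of White (see \cite{Th}): {\it if $\rho$ is a positive admissible weight on $H$, then the map $H\to S$ is homotopic to a piecewise linear $1$-Lipschitz map $\psi:(H,\rho)\to G$, where the petals of $G$ have length one.}

\begin{lemma}\label{up}
Let $\rho$ be an admissible weight on $H$ and let $u$ be a weight on $G_j$. There is a weight $w$ on $f^{-j}(H)$ such that $\|w\|_p\le\|\rho\|_p\|u\|_p$ and $\ell_w(\al)\ge\ell_u([\al]_j)$ for every loop $\al$.
\end{lemma}

\begin{proof}
Take $\psi$ as above and put $w(e)=\sum_{e'}a(e,e')u(e')$, where $a(e,e')$ is the total length of the part of $\psi^j(e)$ lying over the unit edge $e'$ of $G_j$. The inequality between lengths is clear. Since $\sum_{e'}a(e,e')\le\rho(f^je)$, H\"older's inequality gives
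$$
w(e)^p\le\rho(f^je)^{p-1}\sum_{e'}a(e,e')u(e')^p.
$$
The map $\psi^j$ is bijective on fibers. So for fixed $e'$, the sum of $a(e,e')$ over the edges $e$ above an edge $\bar e$ of $H$ is at most $\rho(\bar e)$. Now sum over $e$.
\end{proof}

The {\bf load} of a weighted family of edge paths is the function which counts, with weights, the passages through each edge. We often denote a family and its load by the same letter. A {\bf net of depth $m$} is a map $\nu:G\to G_m$ which sends the petals to edge paths and is homotopic in $S$ to the inclusion. Nets exist because $\pi_1(S_m)\to\pi_1(S)$ is onto. A {\bf random net} is a finitely supported probability measure on the nets of a given depth. Its {\bf cost} is $\|A\|_q$, where $A$ is the expected load of the images of the petals.

\begin{lemma}\label{down}
Let $\nu$ be a random net of depth $m$ and cost $B$, and let $w$ be a weight on $G_{m+j}$. Then the weight $u(e)=\mathbb E\,\ell_w(\nu^j(e))$ on $G_j$ satisfies $\|u\|_p\le B\|w\|_p$, and $\ell_u[\g]\ge\ell_w[\g]$ for all $\g$.
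\end{lemma}

\begin{proof}
The second claim is clear. Let $a(e,e')$ be the expected number of passages of $\nu^j(e)$ through $e'$. For fixed $e'$ we have $\sum_ea(e,e')=A(f^je')$. For fixed $e$, the sum of $a(e,e')$ over the edges $e'$ above $\bar e$ is at most $A(\bar e)$. By H\"older's inequality,
$$
u(e)\le\Big(\sum_{e'}a(e,e')A(f^je')^{q-1}\Big)^{1/q}
\Big(\sum_{e'}\frac{a(e,e')}{A(f^je')}\,w(e')^p\Big)^{1/p}.
$$
The first factor is at most $B$. The $p$-th powers of the second factor add up to at most $\|w\|_p^p$.
\end{proof}

We record the consequences of these two lemmas.

\indent $\bullet$ $E_{n+j}\le E_nE_j$. By duality, $\|[\sigma]_j\|_q\le E_n\|\sigma\|_q$ for every weighted family $\sigma$ of loops in $G_{n+j}$. \\
\indent $\bullet$ If there is a random net of depth $m$ and cost $B$, then $E_j\le BE_{m+j}$. \\
\indent $\bullet$ Independent random nets $\nu_1,\nu_2$ of depths $m,m'$ compose to a random net $\nu_2^m\circ\nu_1$ of depth $m+m'$. Its cost is at most the product of the costs. \\
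\indent $\bullet$ ({\it Change of level}.) A weight on $G_n$ can be replaced by a weight on $G_{n+1}$, or on $G_{n-1}$, whose norm is at most $C$ times larger, without shortening any class.

We also use the following form of the Hahn-Banach theorem.

\indent (M) Let $\mathcal A$ be a set of loads on a graph. Suppose that for each weight $\rho$ with $\|\rho\|_p\le1$ there is $A\in\mathcal A$ with $\langle\rho,A\rangle\le K$. Then a convex combination of elements of $\mathcal A$ has $q$-norm at most $2K$.

\subsection{Conformal dimension}

Let $X_n$ be the infimum of $\|\rho\|_p$ over the weights on $G_n$ for which $\ell_\rho(\al)\ge1$ whenever $\al$ is an edge path with $|\al|\ge1$. Cutting a path into pieces shows that such a weight satisfies $\ell_\rho(\al)\ge c|\al|-1$ for all $\al$. Hence $E_n\le CX_n$. Pulling weights back by $f$ and using (\ref{exp}), we get $X_{n+1}\le(\deg f)^{1/p}X_n$, and also
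\begin{equation}\label{pull}
X_{n+k}\le(\deg f)^{k/p}\|\rho\|_p\quad\text{if }\ \ell_\rho(\al)\ge|\al|-R\text{ on }G_n\text{ and }\La^k\ge R+1.
\end{equation}

We measure distances in $J$ with a visual metric $d_J$ \cite[Chapter 3]{HP1}. It is quasisymmetric to the spherical metric, and $f$ is locally a similarity of ratio $a>1$ for it. Recall that $J$ is connected and locally connected. Pulling back by $f^n$ gives the usual bounded geometry. Every point of $V_n$ is at bounded $d_n$-distance from $J$ and from $G_n$. Two points of $J$ are at bounded $d_n$-distance if and only if their $d_J$-distance is $O(a^{-n})$, and in that case they are joined by a curve in $J$ of diameter $O(a^{-n})$. So each edge of $G_n$ is near boundedly many balls of the cover at scale $a^{-n}$, and conversely. Each edge path is shadowed by a curve in $J$, and each curve in $J$ is shadowed by an edge path without repeated edges. Weights pass between edges and balls by summing over neighbors, which changes norms by a bounded factor. Moduli at comparable scales are comparable, so only the scales $a^{-n}$ need to be considered.

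Let $\mathcal F_\de$ be the family of curves in $J$ of diameter at least $\de$, for a small $\de$. It follows from the above that $X_n\to0$ if and only if $\Mod_p(\mathcal F_\de,a^{-n})\to0$. By the theorem of Carrasco Piaggio and Keith-Kleiner \cite{Ca}, applied to the approximately self-similar space $J$, {\it this happens for every $p>Q$ and for no $p<Q$.}

\begin{proposition}\label{dim}
If $p>Q$, then $E_n\to0$ exponentially. If $p\le Q$, then $E_n\ge1$ for all $n$. If $p=Q$, then $E_n^{1/n}\to1$.
\end{proposition}

\begin{proof}
The first claim follows from $E_n\le CX_n$ and submultiplicativity.

Suppose that an admissible weight $\rho$ on $G_m$ has $\|\rho\|_p<1$. Then $\|\rho\|_s<1$ for some $s\in(1,p)$. Repeated use of Lemma \ref{up} gives weights $w_k$ on $G_{km}$ with $\|w_k\|_s\le C\|\rho\|_s^k$. In the proof of that lemma, an open edge path is replaced by an edge path in $G_j$ which is no longer, and which is homotopic to it up to two end pieces of bounded $d_j$-length. The $d_0$-lengths of all these end pieces have a bounded sum. So $\ell_{w_k}(\al)\ge c|\al|-C$. By (\ref{pull}), $X_n\to0$ for the exponent $s$. Hence $Q\le s<p$, which proves the second claim.

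Finally $G_n$ has $C(\deg f)^n$ edges. Comparing the $Q$-norm with the $s$-norm for $s>Q$ gives $\limsup E_n^{1/n}\le(\deg f)^{1/Q-1/s}$ at the exponent $Q$. Let $s\to Q$.
\end{proof}

From now on $p=Q>1$.

\section{Multicurves and small maps}

In this section we show that curves which do not cross an invariant multicurve have small modulus, unless (a) or (b) of Theorem \ref{main} holds.

\subsection{Curves parallel to a multicurve}

Let $\G^+$ denote $\G$ together with one peripheral curve around each point of $P$. For a component $\de$ of the preimage of a curve under $f^j$, let $\deg\de$ be the degree of $f^j$ on $\de$.

\begin{lemma}\label{parallel}
(1) Every multicurve has $\la_Q(\G)\le1$. If equality holds, then $\G$ contains a Cantor multicurve with the same eigenvalue. \\
\indent (2) Let $\G$ be stable with $\la_Q(\G)<1$, or empty. There are $\theta<1$ and weights $u_j$ on $G_j$ with $\|u_j\|_p\le C\theta^j$, such that $\ell_{u_j}([\de]_j)\ge\ell(\de)$ for every component $\de$ of $f^{-j}(\G^+)$.
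\end{lemma}

\begin{proof}
For a component $\de$ of $f^{-j}(\G^+)$, the loop $[\de]_j$ has between $\deg\de$ and $C\deg\de$ edges. All these loops together pass through each edge at most $C$ times.

(1) Let $\de$ run over the components of $f^{-j}(\G)$ homotopic to curves of $\G$. Put $\Sigma_j=\sum(\deg\de)^{1-p}$ and $\sigma=\sum(\deg\de)^{1-p}[\de]_j$. Then $\Sigma_j\ge\la_Q(\G)^j$ and $\|\sigma\|_q^q\le C\Sigma_j$. For admissible $\rho$ we have $\Sigma_j\le\langle\rho,\sigma\rangle$. Hence $\Sigma_j\le CE_j^p$, and $\la_Q(\G)\le1$ by Proposition \ref{dim}.

If equality holds, an irreducible block of $A_Q(\G)$ has eigenvalue one. An irreducible multicurve which is not a Cantor multicurve is a single cycle \cite[\S2]{CPT}. Its total degree is at least two, since there is no Levy cycle, so its eigenvalue is less than one.

(2) Let $\de$ run over the non-trivial components of $f^{-j}(\G^+)$, and put
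$$
u_j=C\sum_\de(\deg\de)^{-1}\mathbf 1_{[\de]_j}.
$$
These curves lie in finitely many classes, so the length inequality holds for large $C$. Moreover $\|u_j\|_p^p\le C\sum(\deg\de)^{1-p}$. The last sum is the sum of the entries of $A_Q(\G^+)^j$. This matrix is block triangular. Its diagonal blocks are $A_Q(\G)$ and the block of peripheral curves. The latter has eigenvalue less than one, because each cycle in $P$ is critical.
\end{proof}

\subsection{Small maps}

Let $\G$ be completely stable. We recall the decomposition of \cite{Pi}. For each component $Z$ of $S\sm\G$ there is exactly one component $Z^n$ of $S_n\sm f^{-n}(\G)$ which carries $\pi_1(Z)$. We call it {\bf principal}. A loop in any other component is trivial or homotopic to a power of a curve of $\G^+$. The map $f$ sends principal components onto principal components, and so acts on the finite set of pieces $Z$.

If $Z$ has period $k$, collapsing the ends of $Z^k$ and $Z$ to points turns $f^k:Z^k\to Z$ into a branched covering of a marked sphere. Each cycle of marked points is critical, because this is true in $P$ and there is no Levy cycle. A Thurston obstruction for this covering would be one for $f^k$. By Thurston's theorem with marked points \cite{DH, BCT} it is equivalent to a marked map $(g,P_g)$, the small map. Note that $\#P_g<\#P$. The covering $f^{km}:Z^{km}\to Z$ and the inclusion of $Z^{km}$ in $Z$ agree, up to homotopy, with the corresponding maps for $g^m$.

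For each $Z$, take the core of the covering of $G$ associated with $\pi_1(Z)$. Let $H\to G$ be the disjoint union of these cores, and let $H_n\to G_n$ be its pullback by $f^n$. This is an immersion of bounded multiplicity, and $H_n$ is homotopy equivalent to $S_n\sm f^{-n}(\G)$. A bi-infinite reduced path in $G_n$ lifts to $H_n$ if its image in $G$ does not cross $\G$.

\begin{lemma}\label{small}
(1) Every small map has $\cdim J_g\le Q$. \\
\indent (2) If $\la_Q(\G)<1$ and all the small maps of $\G$ have $\cdim J_g<Q$, then there are admissible weights on the graphs $H_j$ whose norms tend to zero.
\end{lemma}

\begin{proof}
Let $H'_n$ be the union of the principal components of $H_n$. Let $Z$ have period $k$. A cellular homotopy equivalence between the core of $Z$ and a rose for $g$ lifts to all levels with bounded stretch and multiplicity. So for every exponent, the least norm of an admissible weight on the component of $H'_{km}$ belonging to $Z$ is comparable to the energy of $g$ at level $m$. Admissible weights on $G_{km}$ pull back to this component. Now (1) follows from Proposition \ref{dim}, applied to $f$ and $g$ with exponents larger than $Q$.

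In (2), the same proposition gives $\theta<1$ and admissible weights $\rho_n$ on $H'_n$ with $\|\rho_n\|_p\le C\theta^n$. Indeed, a bounded iterate of $f$ maps any principal component to a periodic one whose level is divisible by the period. We pull the weight back by this iterate and use (\ref{exp}). We may take the same $\theta$ as in Lemma \ref{parallel}.

Given a component of $H_j$, let $m\le j$ be the least integer such that $f^m$ maps it to $H'_{j-m}$. If $m=0$ we use the weight $\rho_j$. If $m\ge1$, each loop $\al$ in this component is homotopic in $S_{m-1}$ to a power of a component of $f^{-(m-1)}(\G^+)$, or is trivial. So $\ell_{u_{m-1}}([\al]_{m-1})\ge\ell(\al)$. Apply Lemma \ref{up} twice, first with a fixed admissible weight on $G_1$ and then with $\rho_{j-m}$. We get a weight on $f^{-m}(H'_{j-m})$ which has norm at most $C\theta^j$ and is admissible on all the components with this value of $m$. The sum over $m$ has norm at most $C(j+1)\theta^j$.
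\end{proof}

\section{Invariant laminations}

A {\bf current} on $G_j$ is a finite measure on the compact space of bi-infinite reduced edge paths, invariant under shift and reversal. A reduced loop with $m$ edges defines a current of mass $m$. Loads extend continuously to currents. Currents on $G$ are the geodesic currents of a compact surface with geodesic boundary. We use the following facts \cite{Bo}. The form $i$ extends continuously and bilinearly to currents. A current with $i(\mu,\mu)=0$ is the sum of a measured lamination and weighted peripheral curves. A measured lamination has a bounded number of ergodic components.

The {\bf drift} of a path $\xi$ is $v(\xi)=\lim_{L\to\infty}|\xi[0,L]|/L$. It measures progress in $S$, after the punctures in $f^{-j}(P)\sm P$ have been forgotten. Let $\eta$ be a current. By Kingman's theorem the drift exists $\eta$-almost everywhere and is the same in both directions, and
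$$
v(\eta):=\int v\,d\eta=\inf_L\frac1L\int|\xi[0,L]|\,d\eta .
$$
So $v$ is linear and upper semicontinuous. On loops it is comparable to $\ell$, uniformly in $j$. If $\eta$ lives on a graph with an admissible weight $\rho$, White's map gives
\begin{equation}\label{drift}
v(\eta)\le C\|\rho\|_p\|\eta\|_q .
\end{equation}

\begin{proposition}\label{lam}
Let $(F,P)$ be a marked map and let $\mu$ be a measured lamination on $S$. Suppose that $i(\g,\mu)\le C\,i(F\g,\mu)$ for every loop $\g$ in $F^{-1}(S)$. Put $N=2\#P$. Then almost every non-closed leaf of $(F^N)^*\mu$ has zero drift.
\end{proposition}

\begin{proof}
{\bf Flat structures}. By \cite{HM}, $\mu$ is the vertical foliation of a quadratic differential $\varphi$ which is holomorphic on $S$ and has at most simple poles. Let $\mu^\perp$ be its horizontal foliation. Let $\varphi_t$ be the flat structure obtained by multiplying horizontal lengths by $e^t$ and vertical lengths by $e^{-t}$. Area does not depend on $t$. The infimum $|\g|_t$ of the $\varphi_t$-lengths in a class satisfies
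$$
|\g|_t\le e^t\,i(\g,\mu)+e^{-t}\,i(\g,\mu^\perp)\le2|\g|_t .
$$
On essential curves $|\g|_0$ is comparable to $\ell(\g)$. So the hypothesis and (\ref{exp}) give a constant $C_1\ge1$ such that
\begin{equation}\label{short}
|\g'|_t\le C_1|\g|_t\qquad(t\ge0)
\end{equation}
whenever $\g'$ is an essential component of the preimage of an essential curve $\g$.

Lift the flat structures by $F^N$. Extend $|\cdot|$ to paths in $S$ by retracting radially onto $V$. It is bounded on lifted straight segments of $\varphi$-length at most one, since they turn only boundedly around a puncture. Vertical leaves follow the leaves of the lamination with comparable speed, so drift may be computed along them. Suppose that the proposition fails. Then there are $v_0>0$ and a set $W$ of positive area upstairs, which is a union of non-closed vertical leaves with drift at least $v_0$ in both directions.

\vskip 0.24cm
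{\bf Large squares}. Some minimal component of the vertical foliation of $\varphi$ lies below a part of $W$ of positive area. The first return map to a horizontal segment of length $\epsilon$ cuts this component into a bounded number of rectangles of width at most $\epsilon$. Their interiors are embedded and contain no zero and no marked point. One of them has a lift which meets $W$ in area at least $a_0>0$, where $a_0$ is independent of $\epsilon$. This rectangle is a square for some $\varphi_t$, and $t\to\infty$ as $\epsilon\to0$.

We obtain $t_k\to\infty$ and $\varphi_{t_k}$-squares $R_k$, with lifts $R'_k$ which meet $W$ in area bounded below. After shrinking them slightly, we may assume that a concentric square, larger by a fixed factor, is still embedded and free of zeros and marked points.

\vskip 0.24cm
{\bf A limit surface}. Uniformize the sphere for $\varphi_{t_k}$. Normalize so that one marked point is at infinity, and the flat coordinate of $R_k$ has value $0$ and derivative $1$ at the center. Pass to a subsequence. By Koebe's theorem these coordinates converge. The $\varphi_{t_k}$ are rational differentials with boundedly many zeros and poles. So they converge, away from a finite set, to a non-zero rational differential $\varphi_\infty$. It has finite area, hence only simple poles. Let $P_\infty$ be the set of limits of the marked points. It contains the poles of $\varphi_\infty$.

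Fix $r_0>0$ such that the closed discs $D_z(r_0)$, $z\in P_\infty$, are disjoint, miss the limit square, and contain no limit of zeros except possibly their centers. For $r<r_0/2$, let $Z$ be the complement of the discs $D_z(r)$ and put $\g_z=\partial D_z(r)$. We will take $r$ small and then $k$ large. Then $Z$ is a subsurface of $S$, whose position in $S$ depends on $k$.

\vskip 0.24cm
{\bf Claim}. {\it If a component $\g'$ of $F^{-N}(\g_z)$ has degree one, then it is trivial in $S$.}

A loop which crosses $\g_z$ meets it and must leave $D_z(r_0)$. So its $\varphi_{t_k}$-length has a lower bound independent of $r$. The length of $\g_z$ tends to zero with $r$, because the poles of $\varphi_\infty$ are simple. By (\ref{short}) we can choose $r$ so that $\g_z$ crosses none of its preimages of order at most $N$.

Suppose that $\g'$ is not trivial, and put $\g_i=F^{N-i}(\g')$ for $0\le i\le N$. There is $m$ such that $\g_i$ is essential for $i<m$ and peripheral for $i\ge m$. By (\ref{int}) and the choice of $r$, no two of the $\g_i$ cross. No two essential ones are homotopic, since there is no Levy cycle. Hence $m\le\#P-3$. It follows that $F^{N-m}$ has local degree one at a point of $P$, with $N-m\ge\#P$. This is impossible, because every orbit in $P$ meets a critical point in fewer than $\#P$ steps. The claim is proved.

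\vskip 0.24cm
{\bf A hairpin}. After passing to a subsequence, the covering $F^{-N}(Z)\to Z$ does not depend on $k$, and $R'_k$ lies in a fixed component $Z'$. This component is planar. Filling in its holes gives a branched covering between spheres. The pullback of $\varphi_\infty$ by this covering has a pole, as does every non-zero quadratic differential on the sphere. A pole occurs only at a point of local degree one above a pole $z$ of $\varphi_\infty$. Let $\g'$ be the corresponding boundary curve of $Z'$. By the claim it is trivial in $S$.

Near a simple pole, a vertical leaf comes in along the prong, turns around the pole, and goes out on the other side. So there are a rectangle $O$ near $z$ and $b>0$ with the following property. The leaf from any point of $O$ returns to the horizontal line through that point after a length at least $b$, and together with a horizontal segment of length less than one it forms a loop once around $z$. These loops can be chosen before $r$, so we may assume that they lie in $Z$. The same description then holds for $\varphi_{t_k}$ when $k$ is large.

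Lift these loops to $Z'$ near $\g'$, and let $O'$ be the lift of $O$. The lifted loops are closed, and they are trivial in $S$. In the metric $\varphi$ the horizontal part has length less than one, and the vertical part has length at least $be^{t_k}$. So every point of $O'$ begins a vertical segment which is very long, but on which $|\cdot|$ is bounded. By the definition of $W$ and Egorov's theorem, the area of $W\cap O'$ tends to zero as $k\to\infty$.

\vskip 0.24cm
{\bf Spreading}. The function $\mathbf 1_W$ is constant on vertical leaves. A horizontal translation of bounded $\varphi_{t_k}$-length has $\varphi$-length $O(e^{-t_k})$. The horizontal flow on the orientation cover is continuous in $L^1$, so such a translation changes $\mathbf 1_W$ by $o(1)$ in $L^1$. Hence on each fixed non-singular rectangle of $Z'$, the function $\mathbf 1_W$ is $L^1$-close to a constant for large $k$. Overlapping rectangles have close constants. Since $Z'$ is connected, the area of $W\cap R'_k$ tends to zero. This contradicts the choice of $R'_k$.
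\end{proof}

\section{Thick curves}

For a class $\g$ put
$$
L_n(\g)=\sup\{\ell_\rho[\g]:\ \rho\text{ is a weight on }G_n,\ \|\rho\|_p\le E_n\}.
$$
A bound on $L_n(\g)$ says that the loops in $\g$ have modulus comparable to the total modulus. An infinite set $\mathcal N$ of levels is {\bf good} if there is $K$ such that $E_m\le KE_n$ whenever $m\le n$ and $n\in\mathcal N$.

\begin{proposition}\label{thick}
Suppose that neither (a) nor (b) of Theorem \ref{main} holds. Then $L_n(\g)$ is bounded on $\mathcal N$, for every class $\g$ and every good set $\mathcal N$.
\end{proposition}

It is enough to prove this on a subsequence of an arbitrary good set. By a diagonal argument we may assume that each sequence $L_n(\g)$, $n\in\mathcal N$, is either bounded or tends to infinity. In the first case we call $\g$ {\bf thick}. We must show that all classes are thick.

Enumerate the classes which are not thick. For the $k$-th one take a weight of norm at most $E_n$ which nearly realizes $L_n$, and multiply it by $2^{-k}$. Add all these to an admissible weight of norm at most $2E_n$. We get admissible weights $\rho_n$ with $\|\rho_n\|_p\le3E_n$, such that $\ell_{\rho_n}[\g]$ is bounded if $\g$ is thick and tends to infinity otherwise. Let $\psi_n$ be White's map for $\rho_n$.

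\subsection{The thick subsurface}

\begin{lemma}\label{rules}
(1) If $\g$ is a loop in $S_k$ and $f^k\g$ is thick, then $\g$ is thick. \\
\indent (2) For each $k$, every thick class contains a loop $\g\subset S_k$ such that $f^k\g$ is thick. \\
\indent (3) Let $T_n\subset G_n$ be connected finite unions of arcs, of bounded total $\rho_n$-length. Then the images of the groups $\pi_1(T_n)$ in $\pi_1(S)$ lie in finitely many conjugacy classes. If one of these occurs infinitely often, then all its elements are thick.
\end{lemma}

\begin{proof}
(1) Change $\rho_n$ to a weight $w$ on $G_{n+k}$, and push $w$ forward to $G_n$ by summing over the fibers of $f^k$. The result has norm at most $C_kE_n$. So it gives bounded length to some loop homotopic to $f^k\g$. This loop lifts to a loop of bounded $w$-length homotopic to $\g$.

(2) Change the weight $\rho_n\circ f^k$ on $G_{n+k}$ to level $n$. Thickness gives a loop $\g_n\subset G_{n+k}$ in the class such that $\ell_{\rho_n}(f^k\g_n)$ is bounded. Since $\rho_n$ is admissible, the loops $f^k\g_n$ lie in finitely many classes. One of them occurs infinitely often, and it is thick.

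(3) A spanning tree gives generators of $\pi_1(T_n)$ which are based loops of bounded $\rho_n$-length. The map $\psi_n$ sends them to based loops of bounded length in $G$. So, up to conjugation, there are finitely many possible generating sets in $\pi_1(S)$. A given element of the group is a word of bounded length in these generators.
\end{proof}

Call a class {\bf proper} if it is neither trivial nor a power of a peripheral curve. Let $\G$ be the set of thick classes of essential curves which cross no thick class. It is a multicurve or empty.

\begin{lemma}\label{surface}
Suppose that there is a proper thick class. Then all classes are thick, or $\G$ contains a completely stable multicurve.
\end{lemma}

\begin{proof}
Take finitely many proper thick classes whose geodesics have connected union. They fill an essential subsurface $Y$. Any representatives of these classes also have connected union. This union carries $\pi_1(Y)$, because a regular neighborhood of it, with the complementary discs added, is an essential subsurface which contains all the classes. By Lemma \ref{rules} (3), every loop in $Y$ is thick.

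Starting from one proper thick class, enlarge the family until $Y$ is maximal. A thick class which crossed $\partial Y$ would cross one of the filling classes and enlarge $Y$. So the essential boundary curves of $Y$ belong to $\G$. We conclude:

$(*)$ If a component $Z$ of $S\sm\G$ contains a thick loop which cannot be homotoped into an end of $Z$, then every loop in $Z$ is thick.

Next, $\G$ is stable. Indeed, an essential preimage $\g'$ of $\g\in\G$ is thick by Lemma \ref{rules} (1). If $\g'$ crossed a thick class, then $\g$ would cross a thick class, by Lemma \ref{rules} (2) and (\ref{int}). So the sets of classes of the essential components of $f^{-k}(\G)$ decrease with $k$. Either they stabilize to a completely stable multicurve, or they are empty for some $k$.

In the second case each component of $f^{-k}(\G)$ bounds a disc containing at most one point of $P$. Let $Z'$ be the component of $S_k\sm f^{-k}(\G)$ outside all these discs. It carries $\pi_1(S)$, and the other components contain no proper loop. By Lemma \ref{rules} (2) there is a proper loop $\g\subset S_k$ such that $f^k\g$ is thick. Since $f^k\g$ does not cross $\G$, we may assume that $\g\subset Z'$. The loop $f^k\g$ cannot be homotoped into an end of $Z=f^k(Z')$, because $\g$ is proper and the ends of $Z'$ are not. By $(*)$ all loops in $Z$ are thick. By Lemma \ref{rules} (1), so are all loops in $Z'$.
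\end{proof}

\subsection{Limit currents}

A weight of norm less than $E_n$ is not admissible. Apply (M) to the loads of non-trivial loops, divided by their lengths $\ell$. We get a weighted family $\sigma_n$ of loops in $G_n$ with
$$
\ell(\sigma_n)=1,\qquad\|\sigma_n\|_q\le4/E_n .
$$
For $j\le n$ we have $\|[\sigma_n]_j\|_q\le4E_{n-j}/E_n\le4K$. This is where the goodness of $\mathcal N$ is used. After passing to a subsequence, $[\sigma_n]_j$ converges for each $j$ to a current $\eta_j$ on $G_j$. By upper semicontinuity of the drift,
\begin{equation}\label{eta}
v(\eta_j)\ge c,\qquad\|\eta_j\|_q\le4K\qquad\text{for all }j.
\end{equation}
Let $\mu_j=f^j_*\eta_j$. This current on $G$ is the limit of the weighted classes $f^j\sigma_n$. Passing to the limit in (\ref{int}) gives
\begin{equation}\label{mono}
i(\g,\mu_j)\le i(f^k\g,\mu_{j+k})\qquad\text{for loops }\g\subset S_k.
\end{equation}

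\begin{lemma}\label{closing}
(1) If $i(\mu_j,\mu_k)>0$ for some $j,k$, then there is a proper thick class. \\
\indent (2) $i(\mu_j,\g)=0$ for all $j$ and all $\g\in\G$.
\end{lemma}

\begin{proof}
Change $\rho_n$ to level $n-j$, pull it back by $f^j$, and pair it with $\sigma_n$. This shows that the classes in $f^j\sigma_n$ have representatives in $G_n$ whose weighted total $\rho_n$-length is bounded by a constant $C_j$. In this proof all lengths are $\rho_n$-lengths.

(1) There is $\de>0$ such that for all large $n$ some loops $\al,\be\subset G_n$ satisfy $i(\al,\be)\ge\de\,\ell_{\rho_n}(\al)\,\ell_{\rho_n}(\be)$. Fix a large number $r$. Passing to powers, assume that both loops have length at least $r$. Cut $\al$ into at most $2\ell_{\rho_n}(\al)/r$ arcs of length at most $r$, and likewise $\be$. Fix a lift of each arc to the universal cover of $S$.

The number $i(\al,\be)$ counts the orbits of pairs of lifts of $\al$ and $\be$ whose endpoints are linked. Two such lifts meet. A meeting point gives arcs $\al',\be'$ and an element $g\in\pi_1(S)$ with $\wt\al'\cap g\wt\be'\ne\emptyset$, and these data determine the orbit. So for some pair $\al',\be'$ there are at least $\de r^2/4$ such elements $g$.

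Put $T_n=\al'\cup\be'$. It is connected and has length at most $2r$. Fix one of the elements $g$. For any other one $g'$, the element $g'g^{-1}$ preserves the lift of $T_n$ containing $\wt\al'$. It also moves each point of $\wt\psi_n(g\wt\be')$ by at most $3r$ in the tree $\wt G$. A cyclic group has at most $6r+1$ elements which move a given point this little. So if $r$ was chosen large, the group carried by $T_n$ is not cyclic, and it contains a proper class. Apply Lemma \ref{rules} (3).

(2) Suppose that $i(\mu_j,\g)>0$. Let $\be\subset G_n$ represent $\g$ with bounded length. There are loops $\al\subset G_n$ with $i(\al,\g)\ge\de\,\ell_{\rho_n}(\al)$. As above, an arc $\wt\al'$ of length at most $r=6/\de$ in a lift $\wt\al$ meets three different lifts of $\be$ which are linked with $\wt\al$. Their axes are disjoint, and one geodesic crosses all three. So one of the axes separates the other two. The group carried by $T_n=\al'\cup\be$ contains the stabilizers of the outer two axes. It therefore has limit points on both sides of the middle axis, and contains an element whose axis crosses it. By Lemma \ref{rules} (3) a thick class crosses $\g$. This contradicts $\g\in\G$.
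\end{proof}

\subsection{Proof of Proposition \ref{thick}}

Since (a) and (b) fail, Lemmas \ref{parallel} (1) and \ref{small} (1) show that every multicurve has $\la_Q<1$ and every small map has conformal dimension less than $Q$.

\vskip 0.24cm
{\it Case 1. There is a proper thick class}. Suppose that not all classes are thick. By Lemma \ref{surface}, $\G$ contains a completely stable multicurve. By Lemma \ref{closing} (2), no $\mu_j$ crosses it. So $\eta_j$ lifts to the graph $H_j$ of this multicurve, and lifting does not increase the $q$-norm of the load. Lemma \ref{small} (2) and (\ref{drift}) give $v(\eta_j)\to0$. This contradicts (\ref{eta}).

\vskip 0.24cm
{\it Case 2. There is no proper thick class}. We show that this case does not occur. By Lemma \ref{closing} (1), $i(\mu_j,\mu_k)=0$ for all $j,k$. Write $\mu_j$ as a measured lamination $\mu_j^\circ$ plus peripheral curves. Finite sums of the $\mu_j^\circ$ are measured laminations, so only finitely many ergodic components occur in all, up to scale. Hence there are a lamination $\mu$, possibly zero, and an infinite set $\mathcal J$ such that $\mu_j^\circ$ has the same ergodic components as $\mu$ for $j\in\mathcal J$.

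Let $s>0$ be the difference of two elements of $\mathcal J$ and put $F=f^s$. By (\ref{mono}), $\mu$ satisfies the hypothesis of Proposition \ref{lam}. For $j\in\mathcal J$ with $j\ge sN$, the non-closed part of $f^{j-sN}_*\eta_j$ is bounded by a multiple of $(F^N)^*\mu$. So it has zero drift. By (\ref{exp}), the non-closed part of $\eta_j$ has zero drift as well.

Let $\G_0$ consist of the classes of the essential closed leaves of all the $\mu_j$, and of all their essential iterated preimages. By (\ref{mono}), none of them crosses any $\mu_j$. In particular none crosses a closed leaf, and then by (\ref{int}) no two of them cross. So $\G_0$ is a stable multicurve or empty. The closed leaves of $\eta_j$ are components of $f^{-j}(\G_0^+)$, up to homotopy in $S_j$. Lemma \ref{parallel} (2) gives
$$
v(\eta_j)\le C\langle u_j,\eta_j\rangle\le C\theta^j
$$
for large $j\in\mathcal J$. This contradicts (\ref{eta}). \qed

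\section{From thick curves to the Loewner property}

In \S\S6.1 and 6.2 we assume that neither (a) nor (b) holds.

\subsection{Nets of bounded cost}

A net $\nu$ has a unique equivariant lift $\wt\nu$ to the universal cover of $V$. The {\bf size} of $\nu$ is the largest distance by which $\wt\nu$ moves a point. The size of a random net is the largest size in its support. If $\nu$ has size at most $D$, then $\nu^j$ moves points along paths of $d_j$-length at most $D$. So if $\nu_1$ has depth $m$, and $\nu_1,\nu_2$ have sizes $D_1,D_2$, their composition has size at most $D_1+\La^{-m}D_2$.

\begin{proposition}\label{nets}
The sequence $E_n$ is bounded. There is $K\ge1$ such that for each $n$ there is a random net of depth $n$, cost at most $K$ and size at most $KX_n$.
\end{proposition}

\begin{proof}
Fix a class $\g$ which fills $S$. Let $n$ belong to a good set, and let $\rho$ be a weight with $\|\rho\|_p\le E_n$. Add to $\rho$ an admissible weight of norm at most $2E_n$. By Proposition \ref{thick}, $\g$ has a representative of bounded length for the sum. This loop carries all of $\pi_1(S)$. As in Lemma \ref{rules} (3), the petals are then represented by based loops of bounded length, up to a common conjugation. So there is a net of $\rho$-length at most $C$.

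By (M) there is a random net of depth $n$ and cost at most $C/E_n$. Thus $E_{n+j}\ge(E_n/C)E_j$ for all $j$, and $E_{kn}\ge(E_n/C)^k$. Proposition \ref{dim} gives $E_n\le C$ on the good set. If $E_n$ were unbounded, the levels at which it sets a new record would form a good set on which it tends to infinity. So $E_n$ is bounded. Since $E_n\ge1$, the set of all levels is good.

To control the size, take a weight $w$ as in the definition of $X_n$, with $\|w\|_p\le2X_n$. Apply the first paragraph to $\rho+w/X_n$. The resulting net has bounded $\rho$-length, and its $w$-length is at most $CX_n$. So the lifted image of each petal has diameter at most $CX_n$. In particular each generator of $\pi_1(S)$ moves the point $\wt\nu(\wt o)$ by at most $CX_n$. In a tree, an isometry moves a point by at least twice its distance to the axis, and the axes of two different generators meet only at $\wt o$. Hence $\wt\nu(\wt o)$ is within $CX_n$ of $\wt o$, and the net has size at most $CX_n$. Apply (M) to the nets of this size.
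\end{proof}

\subsection{Nets of bounded size}

\begin{lemma}\label{chain}
Let $B\ge1$. Suppose that for each $m\le n$ there is a random net of depth $m$, size at most $D$ and cost at most $B$. Let $\rho$ be a weight on $G_n$ and let $j_0\le n$. Let $A,A'$ be connected subgraphs of $G_n$ whose images under $f^{j_0}$ have $d_0$-diameter at least $\de$. Then there are points $x\in A$ and $x'\in A'$ with the following property. Every path from $x$ to $x'$ in $V_{j_0}$, of $d_{j_0}$-length at most $L$, is homotopic in $V_{j_0}$ to a path in $G_n$ of $\rho$-length at most $C(D,\de,L)\,B\,\|\rho\|_p$.
\end{lemma}

\begin{proof}
Let $\nu_m$ be the random nets, and take $\nu_0$ to be the identity. Put $N_j=\nu_{n-j}^j:G_j\to G_n$ and $u_j(e)=\mathbb E\,\ell_\rho(N_j(e))$. By Lemma \ref{down}, $\|u_j\|_p\le CB\|\rho\|_p$. Say that an edge of $G_j$ is near $x$ if it lies within $d_j$-distance $C(D)$ of $x$, for a suitable constant $C(D)$. Put
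$$
h(x)=\sum_{j=j_0}^n\ \sum_{e\text{ near }x}u_j(e).
$$

Fix a value of the random nets and a point $x\in G_n$. For $j<n$, the sets $\nu_{n-j}(G)$ and $\nu^1_{n-j-1}(G_1)$ both contain loops in every class. Since some classes cross, the two sets meet, say at $\nu_{n-j}(y)=\nu^1_{n-j-1}(y')$. Join $f^j(x)$ to $y'$ by a path of bounded length in $V_1$. Continue along the tracks of the two nets to $y$, and lift by $f^j$ starting from $x$. We obtain points $y_j\in G_j$ and $y'_j\in G_{j+1}$ with
$$
N_j(y_j)=N_{j+1}(y'_j),\qquad d_j(x,y_j)\le C(D),\qquad d_{j+1}(x,y'_j)\le C.
$$
Put $y_n=x$. The points $y'_j$ and $y_{j+1}$ are joined in $G_{j+1}$ by a path with a bounded number of edges, all near $x$. The images of these paths under $N_{j+1}$ fit together into a path in $G_n$ from $x$ to $N_{j_0}(y_{j_0})$. Its expected $\rho$-length is at most $Ch(x)$. It is homotopic in $V_{j_0}$ to a path of $d_{j_0}$-length at most $C\sum_j\La^{j_0-j}\le C$.

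Do the same at $x'$. Join the two chains by the $N_{j_0}$-image of a path in $G_{j_0}$, chosen to give the required homotopy class. That path has at most $C(D,L)$ edges. So some value of the random nets gives a total length at most $C(h(x)+h(x')+B\|\rho\|_p)$.

It remains to choose $x$ and $x'$. For $t\in[0,\de/2]$ choose measurably a point $x(t)\in A$ with $d_0(f^{j_0}x(t),f^{j_0}x(0))=t$. Let $m_j(e)$ be the measure of the set of $t$ for which $e$ is near $x(t)$. Then $\sum_em_j(e)\le C$ and $m_j(e)\le C\La^{j_0-j}$. Hence $\|m_j\|_q\le C\La^{(j_0-j)/p}$, and
$$
\int h(x(t))\,dt\le\sum_j\|u_j\|_p\|m_j\|_q\le CB\|\rho\|_p.
$$
Choose $x=x(t)$ with $h(x)$ at most the average, and choose $x'$ in the same way.
\end{proof}

\begin{proposition}\label{boot}
The sequence $X_n$ is bounded. Hence there are random nets of all depths with uniformly bounded cost and size.
\end{proposition}

\begin{proof}
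Put $X^*_n=\max(1,X_0,\dots,X_n)$ and $b=\log\deg f/(p\log\La)$.

{\bf From nets to paths}. We claim that the hypothesis of Lemma \ref{chain} implies $X_n^*\le C(D)B^b$. Let $m\le n$, and let $\rho$ be an admissible weight on $G_m$ of bounded norm. Let $\al$ be an edge path with $|\al|$ large. Let $A$ and $A'$ be its shortest initial and final subpaths with $|\cdot|\ge1$. Their diameters are bounded below. Take $x\in A$ and $x'\in A'$ from the lemma, with $j_0=0$.

The part of $\al$ from $x$ to $x'$ can be closed up, by a path of bounded $d_0$-length, to a loop with $\ell\ge c|\al|-C$. This is because any reduced word becomes cyclically reduced when a suitable letter is appended. By the lemma, the closing path may be taken in $G_m$ with $\rho$-length at most $C(D)B$. Admissibility gives
$$
\ell_\rho(\al)\ge c|\al|-C(D)B.
$$
By (\ref{pull}), $X_{m+k}\le C(D)B^b$ for an integer $k$ with $\La^k\le C(D)B$. The levels below $k$ satisfy the same bound, since $X_{j}\le(\deg f)^{j/p}X_0$. The claim follows.

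{\bf From paths to nets}. Take $K$ from Proposition \ref{nets}. Fix $m_0$ so large that $\kappa=\log K/(m_0\log\La)$ satisfies $b\kappa\le1/2$. Given $n$, let $k\ge0$ be the least integer with $\La^{km_0}\ge X_n^*$. For $m\le n$ write $m=lm_0+r$, where $l=\min(k,\lfloor m/m_0\rfloor)$. Compose $l$ independent copies of the random net of depth $m_0$, and then the random net of depth $r$.

The sizes of the first $l$ factors contribute a geometric series. If $l=k$, the last factor contributes at most $\La^{-km_0}KX_n^*\le K$. If $l<k$, then $r<m_0$. So the composition has size at most a constant $D$ which depends on $m_0$ but not on $m$ or $n$. Its cost is at most
$$
B=K^{k+1}\le K^2(X_n^*)^\kappa .
$$
The claim now gives $X_n^*\le C(X_n^*)^{1/2}$ with $C$ independent of $n$. So $X_n$ is bounded, and the last assertion follows from Proposition \ref{nets}.
\end{proof}

\subsection{Proofs of the theorems}

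\noindent{\it Proof of Theorem \ref{main}}. Assume that (a) and (b) fail. We verify the Loewner property for $d_J$. Let $A,A'\subset J$ be disjoint continua, with $r=\diam A\le\diam A'$. Put $\Delta=\Delta(A,A')$, and let $a^{-n}\le r$. Moduli are taken at the scale $a^{-n}$.

{\bf Upper bound}. For $R\ge a^{-n}$, the curves which cross an annulus $B(x,2R)\sm B(x,R)$ have modulus at most $C$. This is clear if $R$ is comparable to $a^{-n}$. Otherwise choose $j\le n$ such that $a^{-j}$ is a small fixed multiple of $R$, up to a factor $a$. Each of the curves is then shadowed, near the annulus, by an edge path $\al$ with $|f^j\al|\ge1$. Take a weight on $G_{n-j}$ as in the definition of $X_{n-j}$, and pull it back by $f^j$ to the edges near the annulus. The map $f^j$ has bounded multiplicity on these edges, so Proposition \ref{boot} gives the bound.

If $\Delta$ is large, about $\log\Delta$ well separated annuli of this kind lie between $A$ and $A'$. Averaging their weights gives
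$$
\Mod_p(\mathcal F(A,A'),a^{-n})\le C(\log\Delta)^{1-p}.
$$
For arbitrary $\Delta$, cover $A$ by balls of radius $\max(\Delta r/4,a^{-n})$. Their number is bounded in terms of $\Delta$. For each of them use the annulus bound if $\Delta r/4\ge a^{-n}$, and otherwise put weight one on the balls of the cover which meet it. These two estimates provide the function $\Psi$.

{\bf Lower bound}. Suppose that $\Delta\le t$. Replace $A$ and $A'$ by subcontinua of diameter comparable to $r$ which contain a closest pair of points. Choose $j_0$ with $a^{-j_0}$ comparable to $r$, such that the images of both continua under $f^{j_0}$ have diameter bounded below. Any two points of $A\cup A'$ are at $d_{j_0}$-distance at most $L(t)$.

If $n-j_0$ is less than a large constant, some curve from $A$ to $A'$ meets at most $C(t)$ balls, and the modulus is at least $c(t)$. Otherwise retract $A$ and $A'$ into $G_n$, moving points by a bounded $d_n$-distance. Transfer a given weight $\rho$ from the balls to the edges, and apply Lemma \ref{chain} with the nets of Proposition \ref{boot}. The resulting path is shadowed by a curve in $J$ from $A$ to $A'$ of weight at most $C(t)\|\rho\|_p$. So the modulus is at least $C(t)^{-p}$. This provides the function $\Phi$. \qed

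\vskip 0.24cm
\noindent{\it Proof of Theorem \ref{models}}. Apply Theorem \ref{main}, and pass to the small map as long as (b) holds. The number of marked points decreases, so we reach a factor $g$ with $\cdim J_g=Q$ which satisfies (a) or (c). A Cantor multicurve of $g$ is a Cantor multicurve of an iterate of $f$, whose matrix is at least as large in every entry. Its eigenvalue is then one by Lemma \ref{parallel} (1). In case (c), $J_g$ is a nowhere dense, locally connected continuum in the sphere without local cut points. So it is a carpet by Whyburn's theorem \cite{Wh}. \qed

\vskip 0.24cm
\noindent{\it Proof of Corollary \ref{indec}}. A Cantor multicurve is contained in a completely stable one \cite[\S2]{CPT}, so (a) and (b) fail. If $J_f$ is a carpet, then $Q>1$ by \cite{Pa}, and Theorem \ref{main} gives (c). The converse follows from Whyburn's theorem as above. \qed

\subsection{Perspectives}

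We close with three questions which are left open here.

(1) Can (c) hold together with (a) or (b)? Among general self-similar spaces, the combinatorial Loewner property does not prevent a porous subset from having the full conformal dimension \cite{AE}. We do not know whether this happens for Julia sets.

(2) We have assumed that there is no critical point in the Julia set. Without this assumption, flexible Latt\`es maps have invariant irrational laminations, so Proposition \ref{lam} needs an exception. Is this the only change required for general post-critically finite maps?

(3) Which of the carpets in case (c) attain their conformal dimension? The combinatorial Loewner property does not imply attainment in general \cite{AE}.

\begin{thebibliography}{CGZ}

\bibitem[AE]{AE} R. Anttila and S. Eriksson-Bique, On constructions of fractal spaces using replacement and the combinatorial Loewner property, arXiv preprint (2024).

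\bibitem[Bo]{Bo} F. Bonahon, Bouts des vari\'et\'es hyperboliques de dimension 3, Ann. of Math. 124 (1986), 71--158.

\bibitem[BoK]{BoK} M. Bonk and B. Kleiner, Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary, Geom. Topol. 9 (2005), 219--246.

\bibitem[BK]{BK} M. Bourdon and B. Kleiner, Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups, Groups Geom. Dyn. 7 (2013), 39--107.

\bibitem[BCT]{BCT} X. Buff, G. Cui and L. Tan, Teichm\"uller spaces and holomorphic dynamics, in: Handbook of Teichm\"uller theory, Vol. IV, Eur. Math. Soc., 2014.

\bibitem[Ca]{Ca} M. Carrasco Piaggio, On the conformal gauge of a compact metric space, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 495--548.

\bibitem[Cl]{Cl} A. Clais, Combinatorial modulus on boundary of right-angled hyperbolic buildings, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem[CGZ]{CGZ} G. Cui, Y. Gao and J. Zeng, Invariant graphs in Julia sets and decompositions of rational maps, arXiv:2408.12371.

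\bibitem[CPT]{CPT} G. Cui, W. Peng and L. Tan, Renormalizations and wandering Jordan curves of rational maps, Comm. Math. Phys. 344 (2016), 67--115.

\bibitem[CYY]{CYY} G. Cui, F. Yang and L. Yang, Decomposition of rational maps by stable multicurves, arXiv:2309.03464.

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, Acta Math. 171 (1993), 263--297.

\bibitem[DHS]{DHS} D. Dudko, M. Hlushchanka and D. Schleicher, A canonical decomposition of postcritically finite rational maps and their maximal expanding quotients, arXiv:2209.02800.

\bibitem[HP1]{HP1} P. Ha\"{\i}ssinsky and K. M. Pilgrim, Coarse expanding conformal dynamics, Ast\'erisque 325 (2009).

\bibitem[HP2]{HP2} P. Ha\"{\i}ssinsky and K. M. Pilgrim, Thurston obstructions and Ahlfors regular conformal dimension, J. Math. Pures Appl. 90 (2008), 229--241.

\bibitem[HP3]{HP3} P. Ha\"{\i}ssinsky and K. M. Pilgrim, Quasisymmetrically inequivalent hyperbolic Julia sets, Rev. Mat. Iberoam. 28 (2012), 1025--1034.

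\bibitem[HP4]{HP4} P. Ha\"{\i}ssinsky and K. M. Pilgrim, Minimal Ahlfors regular conformal dimension of coarse conformal dynamics on the sphere, arXiv:1103.4019.

\bibitem[HM]{HM} J. Hubbard and H. Masur, Quadratic differentials and foliations, Acta Math. 142 (1979), 221--274.

\bibitem[KP]{KP} J. Kahn and I. Park, Puncture-forgetting maps for measured foliations and applications in Teichm\"uller space and complex dynamics, arXiv:2607.27552.

\bibitem[Kl]{Kl} B. Kleiner, The asymptotic geometry of negatively curved spaces: uniformization, geometrization and rigidity, Proc. ICM 2006, Vol. II, 743--768.

\bibitem[Ma]{Ma} H. Masur, Hausdorff dimension of the set of nonergodic foliations of a quadratic differential, Duke Math. J. 66 (1992), 387--442.

\bibitem[Mc]{Mc} C. McMullen, Automorphisms of rational maps, in: Holomorphic functions and moduli I, Springer, 1988, 31--60.

\bibitem[Pa]{Pa} I. Park, Julia sets with Ahlfors-regular conformal dimension one, arXiv:2209.13384.

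\bibitem[Pi]{Pi} K. M. Pilgrim, Combinations of complex dynamical systems, Lecture Notes in Math. 1827, Springer, 2003.

\bibitem[PT]{PT} K. M. Pilgrim and D. P. Thurston, Ahlfors-regular conformal dimension and energies of graph maps, arXiv preprint (2021).

\bibitem[Th]{Th} D. P. Thurston, Elastic graphs, Forum Math. Sigma 7 (2019).

\bibitem[Wh]{Wh} G. T. Whyburn, Topological characterization of the Sierpi\'nski curve, Fund. Math. 45 (1958), 320--324.

\end{thebibliography}
\end{document}
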